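# Conformal invariance of the free uniform spanning tree in arbitrary planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the uniform spanning tree with free boundary conditions has a conformally invariant scaling limit in every planar domain, whatever the regularity of its boundary and the number of its boundary components. We also give a necessary and sufficient condition on the approximating graphs for the branches to converge to this limit.

## 1. Introduction

Schramm [S] and Lawler, Schramm and Werner [LSW] proved that the uniform spanning tree of $\delta\mathbb Z^2\cap D$, with free boundary conditions, has a conformally invariant limit as $\delta\to0$. Their theorem requires $D$ to be bounded by a single $C^1$ curve. Here we remove all assumptions on $D$. Theorem 4.2 shows that the limit exists and is conformally invariant for every connected open set $D\subset\mathbb C$. The boundary may have positive area and uncountably many components. Theorem 5.1 identifies exactly which lattice approximations may be used.

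The main difficulty occurs in infinitely connected domains. There a limiting branch between two interior points can pass through the boundary (Example 5.3). A description of the tree on compact subsets of $D$ does not by itself say which incoming strand is joined to which outgoing strand, and no random walk estimates are available near such a boundary. Our central estimate, Theorem 2.5, deals with this. It says that the connections made through the boundary are stable in total variation under a change of the approximating graph.

We now review related work and define the objects of the paper. Loop-erased walk with absorbing boundary was treated in finitely connected domains by Zhan [Z]. Cycle-rooted forests and $\mathrm{SLE}_2$ loops on surfaces were studied in [KK, BD]. Benoist, Dumaz and Werner [BDW] added the length parametrization to the convergence of the free tree in simply connected domains. We know of no earlier convergence theorem for the free tree in general infinitely connected domains. The difficulty above has a counterpart on infinite graphs. Hutchcroft and Nachmias [HN] proved that the free spanning forest of a proper plane graph of bounded degree is connected, and announced an example, analyzed with Kozma, showing that properness cannot be dropped. Gwynne and Sung [GS] observed that Wilson's algorithm for a reflected walk breaks down when the loop erasure reaches infinity.

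Let $D\subset\mathbb C$ be a domain. Write $\mathcal D(D)$ for the space of $f\in C^\infty(D)$ with $\mathcal E_D(f):=\int_D|\nabla f|^2<\infty$. For a set $F$ of edges, put $\mathcal E_F(f)=\sum_{xy\in F}(f(x)-f(y))^2$. Let $\delta_n\to0$, and let $G_n$ be a finite connected subgraph of $\delta_n\mathbb Z^2$. We call $(G_n)$ *admissible* for $D$ if the following hold.

**(A1)** For each compact $K\subset D$ and all large $n$, $G_n$ contains every lattice edge that meets $K$.

**(A2)** For each $f\in\mathcal D(D)$ there are functions $f_n$ on $G_n$, equal to $f$ on any given compact subset of $D$ for large $n$, such that $\limsup_n\mathcal E_{G_n}(f_n)\le\mathcal E_D(f)$.

Every domain has admissible sequences. Indeed, (A1) implies (A2) if all edges of $G_n$ lie in $D$ at distance at least $c\delta_n$ from $\partial D$, for a fixed $c>0$. Graphs with such a margin, and a one-sided energy inequality for them, were used by Burdzy and Chen [BC, Theorem 2.1] to approximate reflecting Brownian motion.

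Let $\widehat D$ be the end compactification of $D$. It is obtained from the Riemann sphere by collapsing each component of the complement of $D$ to a point. Let $p$ be the quotient map. The space $\widehat D$ is compact and metrizable, $\widehat D\setminus D$ is totally disconnected, and conformal maps between domains extend to homeomorphisms of these compactifications. Write $\mathcal H(X)$ for the space of nonempty compact subsets of $X$, with the Hausdorff topology. Let $T_n$ be the uniform spanning tree of $G_n$, and let $[x,y]$ be its branch from $x$ to $y$. As in [S], we record the tree by
$$
\mathfrak T_n=\{(p(x),p(y),p([x,y])):x,y\text{ vertices of }G_n\}\in\mathcal H\big(\widehat D\times\widehat D\times\mathcal H(\widehat D)\big).
$$

Section 2 contains the total variation estimate. Section 3 treats branches that stay inside $D$. The convergence of $\mathfrak T_n$ is proved in Section 4, and the necessity of (A2) in Section 5.

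## 2. Energy estimates and tree counts

We write $Z(G)$ for the number of spanning trees of a multigraph $G$, and $Lf(x)=\sum_{y\sim x}(f(x)-f(y))$. For $x\in\mathbb C$, $x^n$ is a nearest point of $\delta_n\mathbb Z^2$. Lattice functions *converge smoothly* if they and all their difference quotients converge locally uniformly.

We use standard facts on networks and lattice harmonic functions [LL, LP], including the discrete Poincaré inequality on compact subsets of $D$. If $h$ is lattice harmonic in a disc of radius $s\ge10\delta$ about an edge $xy$, then
$$
(h(x)-h(y))^2\le C(\delta/s)^2\,\mathcal E_{\rm disc}(h).\tag{2.1}
$$
If the $u_n$ have locally bounded energy in a domain, are bounded at one point, and $\delta_n^{-2}Lu_n$ converges smoothly, then a subsequence of $u_n$ converges smoothly.

Assume (A1). If $u_n\to u$ smoothly in $D$ and $\limsup_n\mathcal E_{G_n}(u_n)\le\mathcal E_D(u)<\infty$, then convergence of Riemann sums gives
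$$
\inf_K\limsup_n\mathcal E_{G_n\setminus K}(u_n)=0.\tag{2.2}
$$
Here $K$ ranges over compact subsets of $D$, and $G_n\setminus K$ is the set of edges not contained in $K$.

A compact, totally disconnected subset $E$ of a domain $D_0$ is *removable* if it has zero area and $\mathcal D(D_0)$ is dense in $\mathcal D(D_0\setminus E)$ for the energy seminorm. These are the sets negligible for extremal distances of Ahlfors and Beurling [AB, H]. A point is removable.

**Lemma 2.1.** *A sequence satisfying* (A1) *is admissible in each of the following cases.*

(i) *For each $u$ in a dense subset of $\mathcal D(D)$ there are $u_n\to u$ smoothly with $\limsup_n\mathcal E_{G_n}(u_n)\le\mathcal E_D(u)$.*

(ii) *For some $c\in(0,1]$, all edges of $G_n$ lie in $D$ at distance at least $c\delta_n$ from $\partial D$.*

(iii) *$D$ is a smooth Jordan domain and $G_n$ lies within distance $o(1)$ of $D$.*

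(iv) *$D=D_0\setminus E$, where $E$ is removable and $(G_n)$ is admissible for $D_0$.*

**Proof.** (i) Let $f\in\mathcal D(D)$, and let $\phi\in C_c^\infty(D)$ equal 1 on a given compact set. The functions $u_n+\phi(f-u_n)$ equal $f$ on that set. By (2.2), their energies tend to $\mathcal E_D(u+\phi(f-u))$. By the Poincaré inequality this can be made arbitrarily close to $\mathcal E_D(f)$, after adding a constant to $u$ and $u_n$. A diagonal argument gives (A2).

(ii) For $u\in\mathcal D(D)$, let $u_n(x)$ be the average of $u$ over $x+Q$, where $Q=[-c\delta_n/2,c\delta_n/2]^2$. Then $u_n\to u$ smoothly. For an edge $e=xy$, integration along translates of $e$ and the Cauchy–Schwarz inequality give
$$
(u_n(x)-u_n(y))^2\le c^{-2}\int_{e+Q}|\nabla u|^2 .
$$
The sets $e+Q$ lie in $D$ and have bounded overlap. Thus (2.2) holds, the energies converge, and (i) applies.

For (iii), apply (i) to restrictions of functions in $C^\infty(\mathbb C)$. For (iv), apply it to $\mathcal D(D_0)$. ∎

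We next fix some notation. Let $V$ be a domain bounded by finitely many disjoint smooth Jordan curves $\Sigma_1,\dots,\Sigma_m$. Each $\Sigma_j$ bounds its own component $U_j$ of $\mathbb C\setminus\overline V$. Let $\rho$ be the signed distance to $\partial V$, negative in $V$. Choose $a>0$ so that $\{|\rho|\le6a\}$ is a tubular neighborhood of $\partial V$. The mesh $\delta$ is always small in terms of $V$ and $a$.

Let $G'\subset G$ be finite connected subgraphs of $\delta\mathbb Z^2$. Assume that both contain all edges meeting $\{|\rho|\le5a\}$, and that they coincide in $V$. Let $I$ be the set of their vertices with $\rho\le0$. An edge is *inner* if both its endpoints are in $I$. The other edges of $G$ form a graph $H$. Let $B$ be the set of vertices of $H$ in $I$.

The lattice points of $U_j\cap\{\rho<2a\}$ induce a connected graph. Hence $H$ has exactly $m$ components $H_j$, one for each $U_j$. The same holds for the graph $H'$ obtained from $G'$, and $H_j$ and $H_j'$ meet $B$ in the same set $B_j$. For a partition $\zeta$ of $B$, let $H/\zeta$ be obtained by identifying the vertices in each block.

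**Lemma 2.2.** *There are $\kappa>0$ and $0\le\theta\le C(V,a)$, depending on $G$ and $G'$, such that for every $\zeta$,*
$$
\kappa Z(H'/\zeta)\le Z(H/\zeta)\le e^\theta\kappa Z(H'/\zeta).\tag{2.3}
$$
*If $\{\rho\le6a\}$ is a compact subset of $D$ and $G_n'\subset G_n$ are admissible for $D$, one can take $\theta_n\to0$.*

**Proof.** *Step* 1. For $f:B\to\mathbb R$, let $\Lambda(f)$ and $\Lambda'(f)$ be the least energies of extensions of $f$ to $H$ and $H'$. Then $\Lambda'\le\Lambda$. Let $h$ be the minimizer on $H'$, and let $q(h)$ be its energy in $\{a\le\rho\le4a\}$. We claim that
$$
\Lambda(f)-\Lambda'(f)\le\varepsilon\,q(h)\quad\text{for all }f,\tag{2.4}
$$
with $\varepsilon\le C(V,a)$.

By homogeneity it suffices to bound the left side when $q(h)\le1$. By (2.1), the difference quotients of $h$ are then bounded on $\{3a/2\le\rho\le7a/2\}$. Subtracting a constant on each $H_j'$ changes neither side of (2.4), so we may assume that $h$ is bounded there too.

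Let $\psi$ be smooth, equal to 1 on $\{\rho\le5a/2\}$ and to 0 on $\{\rho\ge3a\}$. Then $\psi h$ extends $f$ to $H$, so
$$
\mathcal E_{H'}(h)=\Lambda'(f)\le\Lambda(f)\le\mathcal E_{H'\cap\{\rho\le2a\}}(h)+C .
$$
This proves (2.4). It also shows that the energy of $h$ outside $\{\rho\le2a\}$ is at most $C$.

*Step* 2. We show that the best constant in (2.4) tends to 0 along admissible sequences. Take any boundary data $f^{(n)}$ with minimizers $h_n$ normalized as in Step 1. Every component of $D\cap\{\rho>2a\}$ meets $\{2a<\rho<3a\}$. Along a subsequence, $h_n$ therefore converges smoothly in $D\cap\{\rho>2a\}$ to a function $h$ of finite energy.

The function $w=(1-\psi)h$, extended by zero, lies in $\mathcal D(D)$. Let $w_n$ be given by (A2) for $G_n$. Let $K\supset\{\rho\le4a\}$ be compact in $D$, and let $\phi\in C_c^\infty(D)$ equal 1 on $K$. The function $w_n+\phi(h_n-w_n)$ is defined on the non-inner edges of $G_n$ and equals $h_n$ on $K$. Outside $K$ the energy of $\phi(h_n-w_n)$ tends to 0. Hence
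$$
\Lambda_n(f^{(n)})-\Lambda_n'(f^{(n)})\le\mathcal E_{G_n\setminus K}(w_n)+o(1).
$$
By (2.2), the left side tends to 0. Since this applies to every subsequence, the assertion follows.

*Step* 3. The graphs $H/\zeta$ and $H'/\zeta$ are both connected or both disconnected. Assume the former. Root them at one block of $\zeta$. The matrix-tree theorem and the Schur complement formula give
$$
Z(H/\zeta)=\det\big(L_H|_{H\setminus B}\big)\,\det\big(\Lambda(\mathbf 1_b,\mathbf 1_{b'})\big)_{b,b'},
$$
where $b,b'$ run over the other blocks. Let $\kappa$ be the ratio of the first factors for $H$ and $H'$. It does not depend on $\zeta$.

Choose a $\Lambda'$-orthonormal basis $f_i$ of the span of the $\mathbf 1_b$ that diagonalizes $\Lambda$. Let $h_i$ be the minimizers. By (2.4), the ratio of the second factors lies between 1 and $\exp(\varepsilon\sum_iq(h_i))$. For an edge $xy$ in $\{a\le\rho\le4a\}$, apply (2.1) to all linear combinations of the $h_i$ of unit energy. This gives $\sum_i(h_i(x)-h_i(y))^2\le C\delta^2$. There are $O(\delta^{-2})$ such edges, so we may take $\theta=C\varepsilon$. ∎

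Let $\omega$ be a forest of inner edges on $I$, each component of which meets $B$. Let $\zeta_\omega$ be the partition it induces on $B$. Exactly $Z(H/\zeta_\omega)$ spanning trees of $G$ have inner part $\omega$, and no other inner parts occur. Summing (2.3) gives
$$
\kappa Z(G')\le Z(G)\le e^\theta\kappa Z(G').\tag{2.5}
$$
So the laws of the inner parts of the two uniform trees agree within a factor $e^\theta$. We call this *local comparability*. Letting the larger graph exhaust the lattice, we see that under (A1) the law of $T_n$ on a compact subset of $D$ is comparable, uniformly in large $n$, to that of the uniform spanning tree of $\delta_n\mathbb Z^2$.

The dual of the latter tree is the uniform spanning tree of the dual lattice. We use two known facts about this pair. For every bounded $K$ and all $s,\varepsilon>0$ there is $r>0$ such that, for small $\delta$, each of the following has probability at least $1-\varepsilon$.

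**(F1)** No disc $B(z,r)$ with $z\in K$ meets both a tree path and a dual tree path whose four endpoints lie outside $B(z,s)$.

**(F2)** For a given $z$, no tree path with both endpoints outside $B(z,s)$ meets $B(z,r)$.

The first is the discrete form of the disjointness of the trunk and the dual trunk [S, Theorem 10.7]. The second follows from the positivity of the two-arm exponent [ABNW].

A *cell* is a half-open square of the grid $r\mathbb Z^2$. Let $\mathcal F(K,s,r)$ be the following event. For every tree path $\beta\subset K$ of diameter at least $s$, there is a cell all of whose lattice points are joined to $\beta$ by tree paths, with the cell and these paths lying within distance $s$ of $\beta$. The same is required of dual paths and dual lattice points.

**Lemma 2.3.** *Assume* (A1), *and let the closed $2s$-neighborhood of $K$ be compact in $D$. Then*
$$
\lim_{r\to0}\liminf_n\mathbb P\big(T_n\in\mathcal F(K,s,r)\big)=1 .
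$$

**Proof.** By local comparability we may work in the whole lattice. Given $\beta$, choose a vertex $z$ and a subpath through $z$ with both endpoints outside $B(z,s/3)$. Let $Q$ be the cell containing $z$, and $Q'$ the square of side $s$ centered at $z$.

Suppose some lattice point of $Q$ is not joined to $z$ inside $Q'$. Then two neighboring points of $Q$ are not joined inside $Q'$. By planar duality, the edge between them is crossed by a dual tree path with both endpoints outside $B(z,s/3)$. For small $r$ this is excluded by (F1). The dual statement follows by symmetry. ∎

For a signed measure $\nu$ of total mass zero on the vertices of a connected graph $J$, let
$$
\mathcal R_J(\nu)=\sup\{\nu(f)^2:\mathcal E_J(f)\le1\}.
$$
This quantity does not increase under contraction of edges. If $\xi$ is a spanning subgraph of a plane graph $G$, then $\xi^*$ denotes the spanning subgraph of the dual $G^*$ formed by the duals of the edges not in $\xi$.

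**Lemma 2.4.** *Let $G$ be a finite connected plane graph. Let $\mu_1,\dots,\mu_N$ be probability measures on its vertices and $\nu_1,\dots,\nu_N$ probability measures on its faces. Suppose that all $\mathcal R_G(\mu_i-\mu_j)$ and $\mathcal R_{G^*}(\nu_i-\nu_j)$ are at most $M$, where $M\ge1$. Then at most $(1+M)^{2N}Z(G)$ spanning subgraphs $\xi$ have both of the following properties:*

- *each component of $\xi$ contains the support of some $\mu_i$;*
- *each component of $\xi^*$ contains the support of some $\nu_i$.*

**Proof.** Let $\lambda_0,\dots,\lambda_k$ be probability measures on a connected multigraph $J$. Let $\partial$ be the incidence matrix of $J$, and $Y$ the matrix with columns $\lambda_i-\lambda_0$, $i\ge1$. Delete the row of one fixed vertex from both. Compute the coefficient of $t^k$ in $\det(\partial\partial^{\mathsf T}+tYY^{\mathsf T})$ by the Cauchy–Binet formula, and then use Hadamard's inequality:
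$$
\sum_F\det[\partial_F,Y]^2=Z(J)\det\big(Y^{\mathsf T}(\partial\partial^{\mathsf T})^{-1}Y\big)\le Z(J)\prod_{i=1}^k\mathcal R_J(\lambda_i-\lambda_0).\tag{2.6}
$$
Suppose $F$ is a spanning forest with $k+1$ components, the $i$th containing the support of $\lambda_i$. Adding combinations of the columns of $\partial_F$ replaces each $\lambda_i$ by a point mass. The resulting matrix is the reduced incidence matrix of a tree, so $\det[\partial_F,Y]^2=1$. Thus (2.6) bounds the number of such forests.

Let $\Gamma(\xi)$ be the set of edges lying on cycles of $\xi$. Deleting a bridge of $\xi$ does not change the partition of the faces into components of $\xi^*$. Hence the second property depends only on $\Gamma(\xi)$.

Fix $\Gamma=\Gamma(\xi)$. Then $\xi/\Gamma$ is a spanning forest of $G/\Gamma$. Choose one $\mu_i$ for each of its components, apply (2.6), and sum over the choices. The number of $\xi$ with this $\Gamma$ and the first property is at most $(1+M)^NZ(G/\Gamma)$.

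Now $Z(G/\Gamma)$ is the number of connected spanning subgraphs $\xi'$ with $\Gamma(\xi')=\Gamma$. So it remains to count connected spanning subgraphs with the second property. Their duals are spanning forests of $G^*$. By (2.6), there are at most $(1+M)^NZ(G^*)=(1+M)^NZ(G)$ of them. ∎

The last ingredient is algebraic. For partitions $\sigma,\pi$ of $k$ cyclically ordered points, put $\mathsf M_k(\sigma,\pi)=1$ if they have $k+1$ blocks in total and their join has one block. Otherwise put $\mathsf M_k(\sigma,\pi)=0$. *The matrix $\mathsf M_k$, indexed by noncrossing partitions, is invertible.* Kenyon and Wilson [KW, Section 2] derive this from the meander determinant of [DGG]. They use it to express connection probabilities in planar networks through electrical data, and we use it in the same way.

**Theorem 2.5.** *Let $G_n'\subset G_n$ be admissible for $D$, and let $K\subset D$ be compact. Their uniform spanning trees can be coupled so that, with probability tending to 1,*
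$$
[x,y]_{T_n}\cap K=[x,y]_{T_n'}\cap K\quad\text{for all vertices }x,y\in K .
$$

**Proof.** *Step* 1. Choose $V$ and $a$ so that $K\subset\{\rho<-5a\}$ and $\{\rho\le6a\}$ is compact in $D$. We omit the index $n$. The lattice points with $\rho<-4a$ induce a connected graph, the *core*. Let $R_j$ be the graph induced by the lattice points near $\Sigma_j$ with $-4a\le\rho\le0$.

Fix an inner configuration $\omega$ of positive probability. By (2.3) these are the same for $G$ and $G'$. Call the components of $\omega\cap R_j$, including isolated vertices, *clusters*. A cluster is a *terminal* if it meets $B_j$ and contains a lattice neighbor of the core. Each $R_j$ has at least one terminal. Let $J_j$ be obtained from $H_j$ by identifying the points of $B_j$ in each cluster. The terminals are vertices of $J_j$.

A *grove* is a spanning forest of $J_j$ each component of which contains a terminal. It induces a partition $\pi_j$ of the terminals. Contracting the core to a vertex shows that $J_j$ remains planar when a new vertex is joined to all terminals. So $\pi_j$ is noncrossing for the cyclic order at that vertex. The same order serves for the subgraph $J_j'$ obtained from $H_j'$.

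For $\pi=(\pi_1,\dots,\pi_m)$, let $z(\omega,\pi)$ be the number of tuples of groves inducing $\pi$. Define $z'(\omega,\pi)$ in the same way for $G'$.

Every spanning tree with inner part $\omega$ consists of $\omega$ and a tuple of groves. For any tuple of groves, let $\xi$ be its union with $\omega$. Then $\xi\cap(R_j\cup H_j)$ is a forest, and each of its components contains a neighbor of the core. The partition it induces on those neighbors depends only on $(\omega,\pi_j)$. Hence $(\omega,\pi)$ determines whether $\xi$ is a spanning tree. If it is, $(\omega,\pi)$ also determines all the sets $[x,y]\cap K$, $x,y\in K$.

Such a pair $(\omega,\pi)$ has probability $z(\omega,\pi)/Z(G)$ for $T$ and $z'(\omega,\pi)/Z(G')$ for $T'$. It suffices to show that these two laws are close in total variation.

*Step* 2. Let $K_1=\{-3a\le\rho\le-a\}$ and $\varepsilon>0$. By Lemma 2.3, fix $r$ so that $\mathcal F=\mathcal F(K_1,a/4,r)$ has probability at least $1-\varepsilon$ for both trees when $n$ is large. This event depends only on $\omega$. Let $N$ be the number of cells lying within distance $a/4$ of $K_1$. Constants below may depend on $V,a,r$.

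Let $\omega\in\mathcal F$. Each terminal crosses $K_1$, so it contains all lattice points of one of these cells. There are therefore at most $N$ terminals.

For a tuple $\sigma$ of noncrossing partitions of the terminals,
$$
\prod_jZ(J_j/\sigma_j)=\sum_\pi\prod_j\mathsf M_{k_j}(\sigma_j,\pi_j)\,z(\omega,\pi),
$$
where $k_j$ is the number of terminals of $J_j$. The left side has the form $Z(H/\zeta)$: glue the graphs $J_j/\sigma_j$ together at one terminal each. By (2.3), it differs from $\kappa$ times its analogue for $G'$ by at most $\theta\sum_\pi z(\omega,\pi)$. Inverting the matrices $\mathsf M_{k_j}$ gives
$$
\sum_\pi|z(\omega,\pi)-\kappa z'(\omega,\pi)|\le C\theta\sum_\pi z(\omega,\pi).\tag{2.7}
$$

*Step* 3. The right side of (2.7) also counts subgraphs $\xi$ that are not trees. We claim that nevertheless
$$
\sum_{\omega\in\mathcal F}\sum_\pi z(\omega,\pi)\le CZ(G).\tag{2.8}
$$
Let $\mu_i$ and $\nu_i$ be uniform on the lattice points and on the dual lattice points of the $N$ cells. By the Poincaré inequality inside $V$, the resistances in Lemma 2.4 are bounded uniformly in $n$. It remains to check the two properties in that lemma.

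Every vertex of $I$ is joined in $\omega$ to $B$, and every vertex of $H$ is joined in $\xi$ to a terminal. So each component of $\xi$ contains a terminal, and hence the support of some $\mu_i$.

Let $W$ be a component of $\xi^*$. If it contains all faces, there is nothing to prove. Otherwise the edges separating $W$ from the other faces contain a cycle of $\xi$. Since $\omega$ is a forest, this cycle uses an edge of some $H_j$. Since $\xi\cap(R_j\cup H_j)$ is a forest, the cycle also visits the core. Each edge of the cycle borders a face in $W$. So $W$ contains lattice squares within $O(\delta)$ of both $\{\rho=0\}$ and $\{\rho=-4a\}$. Being connected, $W$ contains a dual path crossing $K_1$. As $\omega\in\mathcal F$, it contains the support of some $\nu_i$. This proves (2.8).

*Step* 4. We have
$$
\Big|\frac{z}{Z(G)}-\frac{z'}{Z(G')}\Big|\le\frac{|z-\kappa z'|}{Z(G)}+\frac{z'}{Z(G')}\Big|1-\frac{\kappa Z(G')}{Z(G)}\Big| .
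$$
By (2.5), (2.7) and (2.8), the total variation distance between the two laws of $(\omega,\pi)$ is at most $2\varepsilon+C\theta_n$. Let $n\to\infty$ and then $\varepsilon\to0$. ∎

## 3. Branches inside the domain

Fix distinct points $\mathbf x=(x_1,\dots,x_\ell)$, $\ell\ge2$. Let $\gamma_n=([x_i^n,x_j^n])_{i<j}$. For a t'uple $\gamma$ of compact sets, let $S(\gamma)$ be their union. We start from the following known result.

**Theorem 3.1** ([S, Theorems 11.1 and 11.3], [LSW]). *Let $\Omega$ be a smooth Jordan domain containing $\mathbf x$. For the free uniform spanning tree on the lattice approximations of $\Omega$ used in* [S], *$\gamma_n$ converges in law in the Hausdorff topology. The limit $\mu_\Omega^{\mathbf x}$ is invariant under conformal maps between such domains. Almost surely $S(\gamma)$ is a compact subset of $\Omega$ with connected complement in $\mathbb C$.*

The cited theorems are stated for the whole ensemble of branches. The version with fixed endpoints follows because, by (F2) for the dual tree, all vertices near a fixed point are joined by branches of small diameter with high probability. By (F2) and local comparability, $S(\gamma)$ also avoids any given point other than the $x_i$ almost surely. The graphs in Theorem 3.1 are admissible by Lemma 2.1(iii).

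Put $o=x_1$. Let $g_n$ be the Green function of $G_n$ rooted at $o^n$:
$$
Lg_n(\cdot,y)=\mathbf 1_y-\mathbf 1_{o^n},\qquad g_n(o^n,y)=0 .
$$
Its analogue for the whole lattice is
$$
g_n^0(x,y)=\alpha_n(x-o^n)+\alpha_n(y-o^n)-\alpha_n(x-y).
$$
Here the potential kernel satisfies $\alpha_n(0)=0$ and $\alpha_n(x)=\frac1{2\pi}\log(|x|/\delta_n)+c_0+O(\delta_n^2/|x|^2)$.

**Lemma 3.2.** *Let $(G_n)$ be admissible for $D$.*

(i) *Let $\sigma_n$ have sum zero, be supported in a fixed compact subset of $D$, and converge smoothly to $\sigma$. The solutions of $Lu_n=\delta_n^2\sigma_n$, $u_n(o^n)=0$, converge smoothly to the unique $u\in\mathcal D(D)$ with $u(o)=0$ and $\mathcal E_D(u,f)=\int\sigma f$ for all $f\in\mathcal D(D)$.*

(ii) *The functions $g_n-g_n^0$ converge locally uniformly on $D\times D$ to a continuous function $\Theta_D$ depending only on $D$ and $o$. If $o\in\Omega\subset D$, then $\Theta_D-\Theta_\Omega$ is invariant under conformal maps of $D$.*

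**Proof.** (i) The Poincaré inequality gives $\mathcal E_{G_n}(u_n)=\delta_n^2\sum\sigma_nu_n\le C\mathcal E_{G_n}(u_n)^{1/2}$. So smooth subsequential limits $u\in\mathcal D(D)$ exist. Test the equation against the functions $f_n$ of (A2). By (2.2) and the Cauchy–Schwarz inequality we may pass to the limit, which gives the stated identity. Testing against the difference of two solutions proves uniqueness.

(ii) Let $y_n\to y\in D$. Let $\psi\in C_c^\infty(D)$ equal 1 near $o$ and $y$. Part (i) applies, after subtraction of a constant, to
$$
g_n(\cdot,y_n)-\psi\cdot\big(\alpha_n(\cdot-o^n)-\alpha_n(\cdot-y_n)\big).
$$
Since $g_n-g_n^0$ vanishes at $(o^n,y_n)$, it follows that $(g_n-g_n^0)(\cdot,y_n)$ converges smoothly to a harmonic function $\Theta_D(\cdot,y)$. The sequence $y_n$ was arbitrary, so the convergence is locally uniform and the limit is continuous.

The function
$$
\mathcal N_D(x)=\Theta_D(x,y)+\frac1{2\pi}\log\frac{|x-o|}{|x-y|}
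$$
has finite energy away from $o$ and $y$. It satisfies $\int_D\nabla\mathcal N_D\cdot\nabla f=f(y)-f(o)$ for $f\in\mathcal D(D)$. These properties and the logarithmic singularities determine it up to a constant, and they are conformally invariant. Finally, $\Theta_D-\Theta_\Omega$ equals $\mathcal N_D-\mathcal N_\Omega$ and vanishes at $x=o$, which fixes the constant. ∎

The next proof describes a change of domain by a Fredholm determinant. This is a standard device in the study of SLE; see [D, BD].

**Theorem 3.3.** *Let $(G_n)$ be admissible for $D$. There is a measure $\mu_D^{\mathbf x}$ of mass at most 1 on $\mathcal H(D)^{\binom\ell2}$, independent of $(G_n)$, such that $\mathbb EF(\gamma_n)\to\mu_D^{\mathbf x}(F)$ for every continuous compactly supported $F$ on that space, extended by zero. The measures $\mu_D^{\mathbf x}$ are conformally invariant.*

**Proof.** *Step* 1. Let $\Omega$ be a smooth Jordan domain containing $\mathbf x$. Let $G_n'$ be its graphs from Theorem 3.1, with trees $T_n'$ and Green functions $g_n'$. Let $S_n$ be lattice trees containing all the $x_i^n$ and converging to a compact set $S\subset D\cap\Omega$. We show that
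$$
\Phi_n(S_n)=\mathbb P(S_n\subset T_n)\big/\mathbb P(S_n\subset T_n')
$$
converges. Let $X$ be the vertex set of $S_n$ without $o^n$. By the matrix-tree theorem and Jacobi's identity for minors,
$$
\mathbb P(S_n\subset T_n)=\det(g_n|_{X\times X}).\tag{3.1}
$$

Put $A_n=g_n-g_n'$. On compact subsets of $D\cap\Omega$ it is harmonic in each variable, and it vanishes when either variable is $o^n$. Take $\chi\in C_c^\infty(D\cap\Omega)$ equal to 1 near $S$. For $t\in S_n$, let
$$
b_n(w,t)=L\big(\chi A_n(\cdot,t)\big)(w).
$$
This vanishes unless $w$ is within $\delta_n$ of the support of $\nabla\chi$. Inverting $L$ on $G_n'$ gives $A_n(s,t)=\sum_wg_n'(s,w)b_n(w,t)$ for $s,t\in X$.

Let $\mathrm{hm}_n(w,\cdot)$ be the hitting distribution of $S_n$ for the random walk on $G_n'$ started at $w$. Its restriction to $X$ is the row vector $g_n'(w,X)(g_n'|_{X\times X})^{-1}$. The identity $\det(1+PQ)=\det(1+QP)$ now gives
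$$
\Phi_n(S_n)=\det(1+\delta_n^2k_n),\qquad k_n(w,z)=\delta_n^{-2}\sum_tb_n(w,t)\,\mathrm{hm}_n(z,t).\tag{3.2}
$$
We may restrict $w,z$ to a fixed compact neighborhood $K_0\subset D\cap\Omega$ of the support of $\nabla\chi$, disjoint from $S$.

*Step* 2. By Lemma 3.2, $\delta_n^{-2}b_n(w,t)$ converges uniformly to
$$
b(w,t)=-\Delta_w\big(\chi(w)(\Theta_D-\Theta_\Omega)(w,t)\big).
$$
To treat $\mathrm{hm}_n$, let $\phi\in C_c^\infty(\Omega)$ and $v_n(z)=\mathrm{hm}_n(z,\phi)$. These functions are bounded. Their energies are bounded too, because $v_n$ minimizes the energy among extensions of $\phi|_{S_n}$. The $S_n$ are connected and have diameters bounded below. By the Beurling estimate [LL], every subsequential limit $v$ is therefore continuous, equal to $\phi$ on $S$, and harmonic in $\Omega\setminus S$.

As in Lemma 3.2(i), $v$ is orthogonal in energy to every $f\in\mathcal D(\Omega)$ that vanishes near $S$. So it has zero normal derivative on $\partial\Omega$. By the maximum principle, $v(z)=\mathrm{hm}(z,\phi)$, where $\mathrm{hm}$ is the hitting distribution of $S$ for reflecting Brownian motion in $\Omega$.

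Thus $k_n$ converges uniformly on $K_0\times K_0$ to the continuous kernel $k(w,z)=\int b(w,t)\,\mathrm{hm}(z,dt)$. Expand (3.2) in principal minors. By Hadamard's inequality, the $j$th term is bounded by $C^jj^{j/2}/j!$. Hence
$$
\Phi_n(S_n)\longrightarrow\Phi_{D,\Omega}(S):=\sum_{j\ge0}\frac1{j!}\int_{K_0^j}\det\big(k(w_i,w_l)\big)_{i,l\le j}\,dw_1\cdots dw_j .\tag{3.3}
$$
The limit does not depend on $\chi$, since the left side does not. If $\Omega\subset D$, it is invariant under conformal maps of $D$. Indeed, $\mathrm{hm}$ and the measure $b(w,t)\,dw$ are invariant when $\chi$ is transported by the map.

*Step* 3. If $\gamma$ is a possible value of $\gamma_n$, then $\{\gamma_n=\gamma\}=\{S(\gamma)\subset T_n\}$. So for $F$ compactly supported in $\{S\subset D\cap\Omega\}$,
$$
\mathbb EF(\gamma_n)=\mathbb E\big[F(\gamma_n')\,\Phi_n(S(\gamma_n'))\big].
$$
Since (3.3) holds along every convergent sequence, compactness shows that $\Phi_n$ is uniformly bounded on the support of $F$ for large $n$. Theorem 3.1 and Skorokhod's representation give convergence, with
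$$
d\mu_D^{\mathbf x}=\Phi_{D,\Omega}(S)\,d\mu_\Omega^{\mathbf x}\quad\text{on }\{S\subset D\cap\Omega\}.\tag{3.4}
$$
Taking $\Omega$ to be a large disc proves the existence of $\mu_D^{\mathbf x}$. It also shows that $\mu_D^{\mathbf x}$-almost every $S$ is a continuum with connected complement.

Such a continuum lies in a smooth Jordan domain $\Omega\Subset D$. So countably many open sets $\{S\subset\Omega\}$ of this kind cover $\mu_D^{\mathbf x}$-almost everything. The same holds in any conformal image of $D$. On each of these sets, both factors in (3.4) are conformally invariant. ∎

## 4. Scaling limit of the free spanning tree

**Lemma 4.1.** *If $D$ is a bounded domain whose boundary consists of finitely many disjoint smooth Jordan curves, then every $\mu_D^{\mathbf x}$ has mass 1.*

**Proof.** It suffices to consider pairs of points. Call a domain *tight* if all its measures $\mu^{x,y}$ have mass 1. By Theorem 3.3 this property is conformally invariant. The disc is tight by Theorem 3.1. So is the punctured disc, by Lemma 2.1(iv) and the remark after Theorem 3.1.

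Let $\Sigma$ be a boundary curve of $D$, and let $\widetilde D$ be the component of $\mathbb C\setminus\Sigma$ containing $D$. It is conformally equivalent to the disc or the punctured disc, so it is tight.

Let $G_n$ be induced by the lattice points of $D$ at distance more than $2\delta_n$ from the boundary. Define $\widetilde G_n\supset G_n$ in the same way for $\widetilde D$, keeping only points of $[-n,n]^2$. These graphs are connected for large $n$, and they are admissible. Fix $x,y\in D$. For small $t>0$, let $V$ be the side of the curve $\{z\in D:\operatorname{dist}(z,\Sigma)=t\}$ that contains $\Sigma$. We may assume that $x,y\notin\overline V$. Lemma 2.2 applies to $G_n\subset\widetilde G_n$ and $V$.

Let $K=\{z\in D:t/3\le\operatorname{dist}(z,\Sigma)\le2t/3\}$. Given $\varepsilon>0$, choose $r$ so that $\mathcal F(K,t/10,r)$ has probability at least $1-\varepsilon$ for large $n$. Suppose that this event occurs and that $[x^n,y^n]$ has an edge $e$ within distance $\eta<t/10$ of $\Sigma$.

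Follow the branch from $e$ in both directions until it has crossed $K$. The two crossings are joined, by tree paths that stay in $V$ and avoid $e$, to vertices $u^n$ and $v^n$, where $u$ and $v$ are centers of cells. The resulting walk from $u^n$ to $v^n$ uses $e$ exactly once. So $[u^n,v^n]$ contains $e$ and consists of inner edges.

There are finitely many choices of $(u,v)$. For each, local comparability bounds the probability of this event by a constant times the corresponding probability in $\widetilde G_n$. Since $\widetilde D$ is tight, the upper limit in $n$ of that probability tends to 0 with $\eta$. As $\varepsilon$ and $\Sigma$ were arbitrary, no mass is lost at $\partial D$. ∎

**Theorem 4.2.** *Let $D\subset\mathbb C$ be any domain, and let $(G_n)$ be admissible for $D$.*

(i) *For distinct $x_1,\dots,x_\ell\in D$, the branches $p([x_i^n,x_j^n])$ converge jointly in law in $\mathcal H(\widehat D)$.*

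(ii) *$\mathfrak T_n$ converges in law to a random compact set $\mathfrak T_D$.*

(iii) *These limits do not depend on $(\delta_n)$ or $(G_n)$. A conformal map of $D$ onto a domain $D'\subset\mathbb C$ carries them to the corresponding limits in $D'$.*

**Proof.** Fix a metric $d$ on $\widehat D$, and measure subsets of the plane through $p$. For each $\varepsilon>0$ there is a compact $K_\varepsilon\subset D$ such that every connected set avoiding $K_\varepsilon$ has $d$-diameter at most $\varepsilon$. Otherwise a Hausdorff limit would give a nondegenerate continuum in $\widehat D\setminus D$. We enlarge $K_\varepsilon$ to contain neighborhoods of the $x_i$. Two paths with the same nonempty intersection with $K_\varepsilon$ are within Hausdorff distance $\varepsilon$.

(i) Exhaust $D$ by bounded smooth domains $V_k\Subset V_{k+1}$. Let $G_{n,k}$ be the graphs for $V_k$ used in Lemma 4.1, and let $\gamma_{n,k}$ be their tuples of branches. Let $\Delta_{n,k}$ be the Prokhorov distance between the laws of $\gamma_n$ and $\gamma_{n,k}$ in $\mathcal H(\widehat D)^{\binom\ell2}$. We claim that
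$$
\lim_{k\to\infty}\limsup_{n\to\infty}\Delta_{n,k}=0 .\tag{4.1}
$$
If not, there are $k_i,n_i\to\infty$ along which $\Delta_{n_i,k_i}$ is bounded below. We may take $n_i$ so large that $G_{n_i,k_i}$ is a connected subgraph of $G_{n_i}$ containing all edges that meet $\overline V_{k_i-1}$. This sequence satisfies (A1) for $D$, and it inherits (A2) by restriction. Theorem 2.5, applied with $K=K_\varepsilon$, gives a contradiction.

By Theorem 3.3 and Lemma 4.1, $\gamma_{n,k}$ converges in law to $\mu_{V_k}^{\mathbf x}$. By (4.1), the measures $\mu_{V_k}^{\mathbf x}$ converge to every subsequential limit law of $\gamma_n$. The state space is compact, so $\gamma_n$ converges in law to
$$
\lim_{k\to\infty}\mu_{V_k}^{\mathbf x}.\tag{4.2}
$$

(ii) Let $x_1,x_2,\dots$ be distinct and dense in $D$. Let $\mathfrak T_n^\ell$ be the part of $\mathfrak T_n$ with endpoints among $x_1^n,\dots,x_\ell^n$. By (i) it converges in law.

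Fix $\varepsilon>0$. Choose $s>0$ so that the closed $4s$-neighborhood of $K_\varepsilon$ lies in $D$, and each disc $B(z,4s)$ with $z\in K_\varepsilon$ has $d$-diameter at most $\varepsilon$. We also take $s$ small compared with the diameter of $K_\varepsilon$. Let $K$ be the closed $2s$-neighborhood of $K_\varepsilon$. Choose $r$ so that $\mathcal F(K,s,r)$ has probability at least $1-\varepsilon$ for large $n$. For large $\ell$, the interior of every cell within distance $s$ of $K$ contains one of $x_1,\dots,x_\ell$.

Suppose $\mathcal F(K,s,r)$ occurs. From any vertex $u$, follow the tree to a first point of $K_\varepsilon$. From the edge reached, follow a tree path of Euclidean diameter between $s$ and $s+\delta_n$. This path is joined, within distance $s$ of it, to some $u'\in\{x_1^n,\dots,x_\ell^n\}$. So $[u,u']$ has $d$-diameter at most $2\varepsilon$. For any vertices $u,v$,
$$
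[u,v]\subset[u,u']\cup[u',v']\cup[v',v],
$$
and the same holds with the two pairs exchanged. Thus $\mathfrak T_n$ and $\mathfrak T_n^\ell$ are within Hausdorff distance $2\varepsilon$ for the maximum metric on the product. As in (i), $\mathfrak T_n$ converges in law, and its limit is $\lim_\ell\lim_n\mathfrak T_n^\ell$.

(iii) Formula (4.2) does not involve the graphs, and it holds for every smooth exhaustion. A conformal map sends a smooth exhaustion of $D$ to one of $D'$. So Theorem 3.3 gives the invariance of the limits in (i). The formula $\lim_\ell\lim_n\mathfrak T_n^\ell$ then gives the assertion for $\mathfrak T_D$. ∎

## 5. Necessity of the energy condition

**Theorem 5.1.** *Let $(G_n)$ satisfy* (A1). *Suppose that for all distinct $x,y\in D$, the branch $p([x^n,y^n])$ converges in law to the limit in Theorem 4.2. Then $(G_n)$ satisfies* (A2).

**Proof.** *Step* 1. Keep the edges of $G_n$ that lie in $D$ at distance at least $\delta_n$ from $\partial D$. Let $G_n'$ be the component containing $o^n$, for a fixed $o\in D$. This sequence is admissible. Put $A_n=g_n'-g_n$. By Rayleigh monotonicity,
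$$
0\le A_n\le g_n'-g_n^0
$$
as quadratic forms. By Lemma 3.2, $A_n$ is locally bounded on $D\times D$. It is harmonic in each variable, so it is locally equicontinuous. We show that $A_n\to0$.

Fix $y\ne o$. The measure $\mu_D^{o,y}$ is nonzero, by Theorem 3.1 in a smooth Jordan subdomain containing $o$ and $y$, and local comparability. Choose a continuous compactly supported $F\ge0$ with $\mu_D^{o,y}(F)>0$. Its expectations for the two sequences of trees have the same positive limit. By (3.1), there are paths $S_n$ from $o^n$ to $y^n$, in a fixed compact subset of $D$, with
$$
\det(g_n|_{X\times X})\big/\det(g_n'|_{X\times X})\ge1-o(1),
$$
where $X$ is the vertex set of $S_n$ without $o^n$. The eigenvalues of the first matrix relative to the second lie in $(0,1]$, so each is at least their product. Hence, uniformly over signed measures $\nu$ on $S_n$,
$$
A_n(\nu,\nu)\le o(1)\,g_n'(\nu,\nu).\tag{5.1}
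$$

Fix a small $t>0$. For $1\le i\le t/\delta_n$, choose one vertex of $S_n$ at sup-distance $i\delta_n$ from $y^n$. Let $\nu_n^y$ be the uniform probability measure on these vertices. Define $\nu_n^o$ likewise, and let $\nu_n=\nu_n^y-\nu_n^o$.

Vertices with indices $i$ and $j$ in the same family are at distance at least $|i-j|\delta_n$. The asymptotics of $\alpha_n$ therefore give $g_n^0(\nu_n,\nu_n)\le C(t)$. By Lemma 3.2, a bound of the same form holds for $g_n'$. By (5.1), $A_n(\nu_n,\nu_n)\to0$. Letting $t\to0$ and using equicontinuity, we get $A_n(y^n,y^n)\to0$. Since $A_n$ is positive semidefinite, it tends to 0 locally uniformly.

*Step* 2. Let $\sigma\in C_c^\infty(D)$ have integral zero. Restrict it to the lattice and subtract a small multiple of a fixed bump function, to obtain $\sigma_n$ as in Lemma 3.2(i). Let $u$ be the limit given by that lemma for $G_n'$. By Step 1, the functions $u_n=\delta_n^2g_n\sigma_n$ on $G_n$ also converge smoothly to $u$. Moreover,
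$$
\mathcal E_{G_n}(u_n)=\delta_n^2\sum\sigma_nu_n\longrightarrow\int\sigma u=\mathcal E_D(u).
$$
These functions $u$ form a dense subspace of $\mathcal D(D)$ modulo constants. Indeed, an element $f$ of the completion that is orthogonal to all of them satisfies $\int\sigma f=0$ for every such $\sigma$, and so is constant. Lemma 2.1(i) completes the proof. ∎

**Corollary 5.2.** *Let $E\subset D$ be compact and totally disconnected, so that $D$ and $D\setminus E$ have the same end compactification. The limiting branches in the two domains have the same law for all pairs of endpoints in $D\setminus E$ if and only if $E$ is removable.*

**Proof.** Let $(G_n)$ be admissible for $D$. By Theorems 4.2 and 5.1, the laws agree exactly when $(G_n)$ is admissible for $D\setminus E$. This holds for removable $E$ by Lemma 2.1(iv).

Conversely, assume that it holds, and let $f\in\mathcal D(D\setminus E)$. Interpolate the functions $f_n$ of (A2) piecewise linearly and take a weak limit. This gives an extension $\tilde f\in H^1_{\rm loc}(D)$ of $f$ with $\mathcal E_D(\tilde f)\le\mathcal E_{D\setminus E}(f)$. So $\nabla\tilde f=0$ almost everywhere on $E$.

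In particular, $\mathbf 1_{D\setminus E}\nabla f$ is curl-free for every $f\in C_c^\infty(D)$. Taking $f$ equal to each coordinate function near $E$, we get $\nabla\mathbf 1_E=0$. Thus $E$ has zero area. Approximating the extensions $\tilde f$ by smooth functions shows that $E$ is removable. ∎

**Example 5.3.** Lemma 4.1 does not extend to all domains. There is a removable compact set $E\subset\mathbb R$ of positive length [AB]. Let $\gamma$ be the limiting branch from $i$ to $-i$ in $\mathbb C$. Since $\mu_{\mathbb C}^{i,-i}\ne0$, it meets $\mathbb R$ with positive probability. By Fubini's theorem,
$$
\int_{\mathbb R}\mathbb P\big(\gamma\cap(E+t)\ne\emptyset\big)\,dt\ge\operatorname{length}(E)\,\mathbb P(\gamma\cap\mathbb R\ne\emptyset)>0 .
$$
Choose $t$ for which the integrand is positive, and let $D=\mathbb C\setminus(E+t)$. By Corollary 5.2, the limiting branch from $i$ to $-i$ in $D$ has the law of $\gamma$. It therefore meets $\partial D$ with positive probability, and $\mu_D^{i,-i}$ has mass less than 1.
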